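\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sO}{\widetilde{O}}

\begin{document}

\title{Blow-ups and Fast Composition of Multivariate Power Series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Power series in a fixed number $n$ of variables can be composed modulo total degree $N$ in $N^{n}(\log N)^{O(1)}$ operations, over any field. Up to logarithms, this is the size of the answer. The algorithm is deterministic and allows the inner map to be arbitrarily singular. Reversion has the same cost over any commutative ring. Such bounds were previously known for $n=1$. The method is to blow up the origin and put the inner map in triangular form at general points of the exceptional divisor.
\end{abstract}

The substitution of a map $g$ into a power series $f$ is nonlinear in $g$ but linear in $f$. In $n$ variables, modulo degree $N$, it is a linear operator on a space whose dimension is of order $N^{n}$. The matrix of this operator has of order $N^{2n}$ entries, all determined by the $O(N^{n})$ coefficients of $g$. One would like to apply the operator in about the time it takes to read $f$ and $g$.

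In one variable this can be done. An auxiliary variable $a$ collects all powers of $g$ into the fraction $1/(1-ag(x))$. Building on \cite{BM}, Kinoshita and Li \cite{KL} observed that a root-squaring step halves the precision in $x$ while it doubles the degree in $a$, so that the size of the fraction stays constant. In $n$ variables the corresponding fraction is $\prod_{i}(1-a_{i}g_{i}(x))^{-1}$. A root-squaring step now halves one precision but doubles $n$ degrees, and the size grows.

Here we obtain the softly linear bound in every dimension. Given $f,g_{1},\dots ,g_{n}\in K[[x_{1},\dots ,x_{n}]]$ with $g_{i}(0)=0$, over any field $K$, we compute all terms of $f(g_{1},\dots ,g_{n})$ of degree less than $N$ in $N^{n}(\log N)^{O(1)}$ operations. For invertible $g$ this follows rather quickly from the univariate theorem, by changing one coordinate at a time. Most of the work concerns singular maps. After one blow-up, the Jacobian minors of $g$ of orders $1,\dots ,n$ single out points at which $g$ is triangular in suitable coordinates. In characteristic zero one such point determines the whole composition. In small characteristic we use many points, and the Frobenius map distributes $f$ among them.

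The problem goes back to Brent and Kung \cite{BK77,BK78}, who gave fast algorithms for composition and reversion in one and in several variables. For two variables their bound for composition is cubic in $N$, up to logarithms, while the data have quadratic size. Much of the later progress came through modular composition. Over arbitrary fields, the algorithms of Neiger, Salvy, Schost and Villard \cite{NSSV} for that problem still lose a power of the size. Over finite fields, Kedlaya and Umans \cite{KU} reached exponent $1+\epsilon $ in bit complexity by lifting to the integers, and Poteaux and Schost \cite{PS} extended their method to multivariate quotient rings. The overhead in that approach is larger than any power of the logarithm \cite{HL}. The theorem of \cite{KL} handles a univariate outer series, even when the inner series is multivariate. Applied to each coefficient of $f$ with respect to the other $n-1$ variables, it gives $N^{2n-1}$ up to logarithms. We know of no earlier softly linear algorithm for general composition with $n\geq 2$.

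Several ingredients are borrowed. The factorization of an invertible map into changes of one coordinate is classical \cite[Theorem 10.7]{Rudin}, and the reduction of reversion to composition by Newton's method is from \cite{BK78}. The blow-up substitution is used for multiplication by Lecerf and Schost \cite{LS}. Normal forms for formal maps under blow-ups were found by Eakin and Harris \cite{EH}, and in positive characteristic by Rond \cite{Rond}. We need a version with a single blow-up and a controlled loss of precision, and we prove it directly. The splitting of $f$ by Frobenius is Bernstein's \cite{Bernstein}. Recombining the pieces by Horner's rule would lose a factor $p^{n}$ in characteristic $p$, and our triangular form removes this loss.

The results are arranged as five Theorems, with the general case last. Throughout, $N\geq 2$ and $\fm=(x_{1},\dots ,x_{n})$. We count additions, subtractions and multiplications in $K$, and over a field also divisions and tests for zero. Until the final Corollary $n$ is fixed, and $\sO(X)$ means at most $c_{n}X(\log N)^{c}$, with $c$ absolute. We use two published facts repeatedly.

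\begin{itemize}
\item[(M)] For univariate polynomials of degree at most $d$ over a commutative ring, the following cost $d(\log d)^{O(1)}$ operations: products, Taylor shifts $F(Y)\mapsto F(Y+b)$, and simultaneous remainders by monic polynomials whose degrees sum to at most $d$. The last includes multipoint evaluation. Over a field, Chinese remaindering has the same cost. Kronecker substitution gives softly linear multiplication in any fixed number of variables \cite{CK,GG}.

\item[(KL)] For polynomials $F,h$ of degree less than $d$ over a commutative ring, $F(h(Y))\bmod Y^{d}$ can be computed in $d(\log d)^{O(1)}$ ring operations. The constant term of $h$ is arbitrary \cite[Theorem 1]{KL}.
\end{itemize}

We work in quotients $R=K[[x]]/I$ of two types. In \emph{type A}, $K$ is any commutative ring and $I=\fm^{N}$. In \emph{type B}, $K$ is a field of characteristic $p\geq 0$, the variables are named $t$ and $w=(w_{2},\dots ,w_{n})$, and $I=(t^{L})+J$ with $2\leq L=O(N)$. The ideal $J$ and an integer $q$ are defined by
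\begin{equation*}
\begin{array}{lll}
J=(w)^{N}, & q=N, & \text{if }p=0\text{ or }p>N\quad \text{(large characteristic)}, \\
J=(w_{2}^{p},\dots ,w_{n}^{p}), & q=p, & \text{if }0<p\leq N\quad \text{(small characteristic)}.
\end{array}
\end{equation*}
The rank $\rho $ of $R$ over $K$ is $O(N^{n})$ in type A and $O(Nq^{n-1})$ in type B.

Call a substitution $x\mapsto h$ \emph{allowed} if all $h_{i}\in \fm$ in type A, and if $h_{1}\in (t)$ and $h_{2},\dots ,h_{n}\in (w)$ in type B. An allowed substitution preserves $I$, so it acts on $R$. If its linear part is invertible, then it maps $\fm$, or each of $(t)$ and $(w)$, onto itself. Its inverse is then allowed too.

\paragraph{Theorem on one coordinate:}

An allowed substitution $x_{k}\mapsto h$ that fixes the other variables can be applied to an element of $R$ in $\sO(\rho )$ operations. If $\partial h/\partial x_{k}(0)$ is a unit with known inverse, the inverse substitution can be computed at the same cost.

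\paragraph{Proof for one coordinate:}

Let $R^{\prime }\subset R$ be the subring spanned by the monomials free of $x_{k}$, and let $d$ be least with $x_{k}^{d}\in I$. Then $R$ is a quotient of $R^{\prime }[x_{k}]/(x_{k}^{d})$, which has rank $O(\rho )$. Applying (KL) over $R^{\prime }$, with (M) for the arithmetic of $R^{\prime }$, we can evaluate any polynomial in $R^{\prime }[Y]$ of degree less than $d$ at any element of $R$ in $\sO(\rho )$ operations. This proves the first claim.

Write $h=E(x_{k})$ with $E\in R^{\prime }[Y]$ of degree less than $d$. The inverse substitution sends $x_{k}$ to a solution $\psi \in \fm R$ of $E(\psi )=x_{k}$. This solution is unique, since $E(a)-E(b)$ is a unit multiple of $a-b$ for $a,b\in \fm R$. Iterate
\begin{equation*}
\psi _{0}=0,\qquad \psi _{i+1}=\psi _{i}-\frac{E(\psi _{i})-x_{k}}{E^{\prime }(\psi _{i})}.
\end{equation*}
The denominator has constant term $\partial h/\partial x_{k}(0)$, so Newton's method gives its reciprocal in $O(\log N)$ products. By Taylor's formula $E(\psi _{i})-x_{k}\in \fm^{2^{i}}R$, and this ideal vanishes after $O(\log N)$ steps. \ $\blacksquare $

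\paragraph{Theorem on invertible maps:}

Let $x\mapsto h$ be allowed, with invertible linear part, and let the inverse of its determinant be given. For $F\in R$, both $F\circ h$ and $F\circ h^{-1}$ can be computed in $\sO(\rho )$ operations. In particular, reversion modulo $\fm^{N}$ costs $\sO(N^{n})$ operations over any commutative ring.

\paragraph{Proof for invertible maps:}

Suppose first that the leading principal minors of the linear part are units with known inverses. Then each list
\begin{equation*}
X^{(k)}=(h_{1},\dots ,h_{k},x_{k+1},\dots ,x_{n}),\qquad 0\leq k\leq n,
\end{equation*}
is a coordinate system given by an allowed substitution, so $I$ has the same description in all of them. The expansion of $h_{k}$ in $X^{(k-1)}$ is an allowed invertible change of one coordinate. Once it is known, the preceding Theorem converts expansions between $X^{(k-1)}$ and $X^{(k)}$ in either direction, and we use this to expand $h_{k+1},\dots ,h_{n}$ in $X^{(k)}$. After $O(n^{2})$ conversions all the changes are known. Reading $F$ as an expansion in $X^{(n)}$ and converting to $X^{(0)}$ gives $F\circ h$. The opposite conversion gives $F\circ h^{-1}$.

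In type B the linear part is block diagonal, and a permutation of $h_{2},\dots ,h_{n}$ makes the leading minors nonzero. In type A write $h=\ell \circ \widetilde{h}$, where $\ell $ is linear and $\widetilde{h}$ has the identity as its linear part. It remains to substitute linear forms. Split a polynomial of degree less than $2^{s}$ in each variable as $\sum_{\epsilon \in \{0,1\}^{n}}x^{2^{s-1}\epsilon }F_{\epsilon }$, treat the $F_{\epsilon }$ recursively, and recombine by (M). The cost satisfies $T(s)\leq 2^{n}T(s-1)+\sO(2^{sn})$, which gives $\sO(N^{n})$. \ $\blacksquare $

\medskip
We turn to singular maps. From now on $K$ is a field and $n\geq 2$. Truncate each $g_{i}$ to degree less than $N$, and then add $x_{i}^{\nu }$ to it, where $\nu $ is the first of $N,N+1$ that is nonzero in $K$. This does not change $f\circ g$ modulo $\fm^{N}$. It makes the Jacobian determinant of $g$ nonzero, since its part of highest degree is $\nu ^{n}(x_{1}\cdots x_{n})^{\nu -1}$. Now blow up the origin, putting
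\begin{equation*}
G_{i}(t,w)=g_{i}(t,tw_{2},\dots ,tw_{n}),\qquad \Omega _{k}=dG_{1}\wedge \cdots \wedge dG_{k}.
\end{equation*}
Expand the forms $\Omega _{k}$ in the basis $dt/t,dw_{2},\dots ,dw_{n}$. Their coefficients are $k\times k$ minors of the matrix $(t\partial _{t}G_{i},\partial _{w_{j}}G_{i})$. These have degree at most $k\nu $ in $t$ and total degree at most $k\nu $ in $w$, so they can all be computed in $\sO(N^{n})$ operations. Because $dx_{1}\wedge \cdots \wedge dx_{n}=t^{n}(dt/t)\wedge dw_{2}\wedge \cdots \wedge dw_{n}$, the form $\Omega _{n}$ is nonzero, and hence so is every $\Omega _{k}$. Write
\begin{equation*}
\Omega _{k}=t^{a_{k}}\Omega _{k}^{\prime },\qquad \Omega _{k}^{\prime }\not\equiv 0\pmod t.
\end{equation*}
Then $a_{n}\leq n\nu $. Let $\Delta _{k}\in K[w]$ be a nonzero coefficient of $\Omega _{k}^{\prime }\bmod t$, \emph{taken from a term containing $dt/t$ whenever there is such a term}. The product $\Delta =\Delta _{1}\cdots \Delta _{n}$ has degree at most $n^{2}(N+1)$. Call $z\in K^{n-1}$ \emph{good} if $\Delta (z)\neq 0$.

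For the next two Theorems fix a good point, translate $w$ so that the point is the origin, and let $\mathcal{A}=K[[t,w]]$. A \emph{frame} is a coordinate system $\xi =(\xi _{1},\dots ,\xi _{n})$ of $\mathcal{A}$ in which $\xi _{1}$ is $t$ times a unit. Set
\begin{equation*}
\theta _{1}=\xi _{1}\frac{\partial }{\partial \xi _{1}},\quad \eta _{1}=\frac{d\xi _{1}}{\xi _{1}},\qquad \theta _{j}=\frac{\partial }{\partial \xi _{j}},\quad \eta _{j}=d\xi _{j}\quad (j\geq 2),
\end{equation*}
so that $dh=\sum_{j}\theta _{j}(h)\eta _{j}$. For every frame the $\eta _{j}$ are a basis of the same $\mathcal{A}$-module. Modulo $t$, the forms $\eta _{1}-dt/t$ and $\eta _{2},\dots ,\eta _{n}$ involve only the $dw_{j}$. So if $\Omega _{k}^{\prime }\equiv \eta _{1}\wedge \alpha +\beta \pmod t$, with $\alpha $ and $\beta $ free of $\eta _{1}$, the \emph{residue} $\alpha $ does not depend on the frame. By the choice of $\Delta _{k}$, the following holds in every frame:
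\begin{equation}
\Omega _{k}^{\prime }(0)\neq 0,\quad \text{and if the residue }\alpha \text{ of }\Omega _{k}^{\prime }\text{ is nonzero, then }\alpha (0)\neq 0.  \label{good}
\end{equation}

For $U\subset \{1,\dots ,n\}$, let $C(U)$ be the ring of series in $\xi $ in which every exponent of every $\xi _{j}$ with $j\notin U$ is zero in $K$. It is the common kernel of the $\theta _{j}$ with $j\notin U$. The ring $C(\emptyset )$ equals $K$ if $p=0$ and $K[[t^{p},w_{2}^{p},\dots ,w_{n}^{p}]]$ otherwise, whatever the frame. Since $C(U)$ is the closed subring generated by $C(\emptyset )$ and the $\xi _{j}$ with $j\in U$, it is unaffected by a change of the remaining coordinates.

\paragraph{Theorem on triangular form:}

At a good point there are a frame $\xi $ and an ordering $j_{1},\dots ,j_{n}$ of $1,\dots ,n$ such that, with $C_{k}=C(\{j_{1},\dots ,j_{k}\})$,
\begin{equation}
G_{k}=\left\{
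\begin{array}{ll}
P_{k}+c_{k}\,\xi _{1}^{e_{k}} & \text{if }j_{k}=1, \\
P_{k}+Q_{k}\,\xi _{j_{k}} & \text{if }j_{k}\neq 1,
\end{array}
\right. \qquad P_{k},Q_{k}\in C_{k-1},\quad c_{k}\in K.  \label{tri}
\end{equation}
Here $e_{k}=a_{k}-a_{k-1}\geq 0$, with $a_{0}=0$. In large characteristic, $j_{1}=1$ and $\xi _{2},\dots ,\xi _{n}\in (w)$.

\paragraph{Proof of triangular form:}

Start with the frame $(t,w)$. Step $k$ will replace the coordinate $\xi _{j_{k}}$, which is never changed afterwards. Before this step put $U=\{j_{1},\dots ,j_{k-1}\}$, and assume inductively that $\Omega _{k-1}^{\prime }$ is a unit times $\eta _{U}=\eta _{j_{1}}\wedge \cdots \wedge \eta _{j_{k-1}}$. For $k=1$ both are $1$.

Expand $G_{k}$ in the current frame, and let $P_{k}$ be the sum of its terms that lie in $C_{k-1}$. The remainder is nonzero, since otherwise $\Omega _{k}=0$. Write
\begin{equation}
G_{k}=P_{k}+\xi _{1}^{e}\,\omega ,\qquad \xi _{1}\nmid \omega .  \label{split}
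\end{equation}
For $j\notin U$ we have $\theta _{j}G_{k}=\xi _{1}^{e}b_{j}$, where $b_{1}=e\omega +\theta _{1}\omega $ and $b_{j}=\theta _{j}\omega $ for $j\geq 2$. Each monomial of $\xi _{1}^{e}\omega $ has nonzero image under some $\theta _{j}$ with $j\notin U$, and distinct monomials cannot cancel under $\theta _{j}$. Thus some $b_{j}$ with $j\notin U$ is not divisible by $t$. From $\Omega _{k}=\Omega _{k-1}\wedge dG_{k}$ we obtain $e=a_{k}-a_{k-1}$ and
\begin{equation*}
\Omega _{k}^{\prime }=(\text{unit})\cdot \eta _{U}\wedge \sum_{j\notin U}b_{j}\eta _{j}.
\end{equation*}

\emph{Case (i): $\xi _{1}^{e}\notin C_{k-1}$.} This means that $1\notin U$ and $e\neq 0$ in $K$. The residue of $\Omega _{k}^{\prime }$ is a unit times $e\,\omega \,\eta _{U}\bmod t$, which is nonzero. By (\ref{good}), $c_{k}=\omega (0)\neq 0$. Put $j_{k}=1$ and replace $\xi _{1}$ by $\xi _{1}(\omega /c_{k})^{1/e}$, taking the root with constant term $1$.

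\emph{Case (ii): $\xi _{1}^{e}\in C_{k-1}$.} Then $\omega (0)=0$ by the definition of $P_{k}$. If $1\notin U$, then $e=0$ in $K$, and so $t\mid b_{1}$. Hence (\ref{good}) gives an index $j\notin U\cup \{1\}$ with $\partial \omega /\partial \xi _{j}(0)\neq 0$. Put $j_{k}=j$, let $Q_{k}$ be the element $\xi _{1}^{e}$ of $\mathcal{A}$, and replace $\xi _{j}$ by $\omega $.

In both cases the result is a frame, $C_{0},\dots ,C_{k-1}$ are unchanged, and (\ref{tri}) holds for $G_{k}$. The differential of any element of $C_{k-1}$ is a combination of the $\eta _{j}$ with $j\in U$. Modulo these forms, $dG_{k}$ is therefore a unit times $t^{e}\eta _{j_{k}}$. This completes the induction.

In large characteristic $\nu =N$, so the $t$-order of $G_{1}$ lies between $1$ and $N$ and is nonzero in $K$. The first step is thus of Case (i). At each later step $1\in U$, so every monomial of $\omega $ contains some $\xi _{j}$ with $j\geq 2$. It follows that $\xi _{2},\dots ,\xi _{n}\in (w)$ at every stage. \ $\blacksquare $

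\medskip
The roots taken in this construction have order invertible in $K$. Any $p$-th powers that would obstruct it are absorbed by $C_{0}$. We may therefore allow $p$-th powers in the coefficients of the outer series as well, and this is needed in small characteristic.

\paragraph{Theorem at one point:}

Let $\Phi (y)=\sum_{r}\varphi _{r}y^{r}$ have degree less than $q$ in each of $y_{1},\dots ,y_{n}$. Suppose that $\varphi _{r}\in K$ in large characteristic, and that $\varphi _{r}\in K[t^{p}]$ has $t$-degree less than $N$ in small characteristic. At a good point, given the $G_{i}$ modulo $J$, one can compute $\Phi (G_{1},\dots ,G_{n})$ modulo $(t^{N})+J$ in $\sO(Nq^{n-1})$ operations.

\paragraph{Proof at one point:}

\emph{Expansions modulo $J$.} Let $\xi $ be any frame occurring in the preceding proof. For $j\geq 2$ define a series $\gamma _{j}$ without constant term by $\xi _{j}(t,0)=\gamma _{j}(\xi _{1}(t,0))$. It is found by a univariate reversion and composition. The substitution
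\begin{equation}
(t,w)\mapsto \bigl(\xi _{1},\ \xi _{2}-\gamma _{2}(\xi _{1}),\ \dots ,\ \xi _{n}-\gamma _{n}(\xi _{1})\bigr)  \label{centre}
\end{equation}
is allowed and invertible. In large characteristic all $\gamma _{j}=0$, and $J=(\xi _{2},\dots ,\xi _{n})^{N}$. In small characteristic $J$ is generated by the elements $\xi _{j}^{p}-\gamma _{j}(\xi _{1})^{p}$. Each class modulo $J$ thus has a unique \emph{reduced expansion}. This is a polynomial in $\xi _{2},\dots ,\xi _{n}$ over $K[[\xi _{1}]]$, of total degree less than $N$ in the first case, and of degree less than $p$ in each variable in the second.

Suppose the frame is known modulo $(t^{L})+J$. To that precision we can pass between expansions in $(t,w)$ and reduced expansions in $\sO(Nq^{n-1})$ operations. It suffices to apply the Theorem on invertible maps to (\ref{centre}), together with Taylor shifts by the $\gamma _{j}$.

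\emph{Computing the frame.} Reduction modulo $J$ either discards monomials or changes exponents by multiples of $p$. It therefore respects the separation of $P_{k}$ from the remainder in (\ref{split}). It also commutes with multiplication by $\xi _{1}$, and it leaves constant and linear terms unchanged. We showed that $\omega $ has a nonzero constant term in Case (i), and a nonzero term linear in $\xi _{j_{k}}$ in Case (ii). So the reduced expansion of $\omega $ is still not divisible by $\xi _{1}$.

Consequently, if $L\geq e+N$, the reduced expansion of $G_{k}$ modulo $t^{L}$ displays $P_{k}$, the integer $e$, the case that applies, a valid index $j_{k}$, and $\omega $ modulo $(t^{L-e})+J$. The root in Case (i) is computed by Newton's method. The new frame is then known modulo $(t^{L-e})+J$. Begin with $L=N+n\nu $. The total loss of precision is $\sum e_{k}=a_{n}\leq n\nu $, so we obtain all the data in (\ref{tri}) modulo $(t^{N})+J$. Convert the $P_{k}$ and $Q_{k}$ to reduced expansions in the final frame.

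\emph{Substituting.} Let $\overline{C}_{k}$ be the image of $C_{k}$ modulo $(t^{N})+J$. It is spanned by the reduced monomials that lie in $C_{k}$ and have $\xi _{1}$-degree less than $N$. Their number is at most
\begin{equation*}
d_{k}=\lceil N/q\rceil \,q^{k}.
\end{equation*}
Indeed, in large characteristic only $k$ variables occur. In small characteristic the count is $Np^{k-1}$ if $1\in \{j_{1},\dots ,j_{k}\}$, and $\lceil N/p\rceil p^{k}$ if not. A product in $\overline{C}_{k}$ costs $\sO(d_{k})$. We multiply by (M), treating $\xi _{1}^{p}$ as the variable in the last of these cases. We then truncate and, in small characteristic, replace $\xi _{j}^{p}$ by $\gamma _{j}^{p}\in K[[\xi _{1}^{p}]]$ for one $j$ at a time.

The $\varphi _{r}$ define elements of $\overline{C}_{0}$. In small characteristic they must be rewritten in terms of $\xi _{1}^{p}$. Modulo $J$ this equals $\xi _{1}(t,0)^{p}$, a series in $t^{p}$ with nonzero linear term. One reversion and $p^{n}$ compositions, all univariate of length $\lceil N/p\rceil $, do the rewriting within the stated cost.

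Now substitute $y_{k}=G_{k}$ for $k=1,\dots ,n$ in turn. Before step $k$ we have $q^{n-k}$ polynomials in $y_{k}$ of degree less than $q$ over $\overline{C}_{k-1}$, one for each monomial in $y_{k+1},\dots ,y_{n}$. Shift each of them by $P_{k}$, and multiply its $i$-th coefficient by $c_{k}^{i}$ or $Q_{k}^{i}$, as (\ref{tri}) prescribes. This takes $\sO(q)$ operations in $\overline{C}_{k-1}$. Then multiply the $i$-th coefficient by $\xi _{1}^{ie_{k}}$ or $\xi _{j_{k}}^{i}$, and sum over $i$. Since $i<q$, these last products only move or discard coefficients. The results lie in $\overline{C}_{k}$, and the step costs $q^{n-k}\,\sO(q\,d_{k-1})=\sO(Nq^{n-1})$. After step $n$, convert back to $(t,w)$. \ $\blacksquare $

\medskip
It remains to undo the blow-up. Take $f$ of degree less than $N$, let $H$ be the truncation of $f\circ g$ to degree less than $N$, and put $\widehat{H}(t,w)=H(t,tw_{2},\dots ,tw_{n})$. The blow-up sends $\fm^{N}$ into $(t^{N})$, so
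\begin{equation}
\widehat{H}\equiv f(G_{1},\dots ,G_{n})\pmod{t^{N}}.  \label{hat}
\end{equation}
Both the $t$-degree and the total $w$-degree of $\widehat{H}$ are less than $N$. Distinct monomials in $x$ give distinct monomials in $(t,w)$, so $H$ can be read off from $\widehat{H}$.

\paragraph{Theorem in large characteristic:}

Suppose that $p=0$ or $p>N$, and that a set $S$ of $(n^{2}+1)(N+1)$ distinct elements of $K$ is given. Then $f\circ g\bmod\fm^{N}$ can be computed in $\sO(N^{n})$ operations.

\paragraph{Proof in large characteristic:}

Compute $\Delta $. At most $\deg \Delta $ values of $w_{2}$ make it vanish identically, so multipoint evaluation on $S$ finds a value $z_{2}$ that does not. Continuing with $w_{3},\dots ,w_{n}$ gives a good point $z$. Translate the $G_{i}$ to $z$ by Taylor shifts, and apply the preceding Theorem with $\Phi =f$. By (\ref{hat}) this gives $\widehat{H}$ modulo $(t^{N})+(w-z)^{N}$. By the degree bounds, this is the full expansion of $\widehat{H}$ at $z$. Translating back gives $H$. \ $\blacksquare $

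\medskip
In small characteristic one point yields only $Np^{n-1}$ coefficients, so about $(N/p)^{n-1}$ points are needed. We cannot afford even to read all of $f$ at each of them. The following proof replaces $f$ at each point by a polynomial $\Phi $ with only $O(Np^{n-1})$ coefficients.

\paragraph{Theorem in any characteristic:}

Let $K$ be any field. For $f\in K[[x_{1},\dots ,x_{n}]]$ and $g_{1},\dots ,g_{n}\in \fm$, a deterministic algorithm computes $f(g_{1},\dots ,g_{n})\bmod\fm^{N}$ in $\sO(N^{n})$ operations in $K$.

\paragraph{Proof in any characteristic:}

Assume for now that a set $S$ as above is given. By the preceding Theorem we may suppose $0<p\leq N$. Put $M=\lceil N/p\rceil $, so that $N\leq pM<2N$, and split
\begin{equation*}
f(y)=\sum_{r\in \{0,\dots ,p-1\}^{n}}y^{r}f_{r}(y_{1}^{p},\dots ,y_{n}^{p}).
\end{equation*}
Let $g^{\ast }$ be obtained from $g$ by raising each coefficient to the power $p$. Then $g_{i}^{p}=g_{i}^{\ast }(x_{1}^{p},\dots ,x_{n}^{p})$. Compute recursively the $p^{n}$ polynomials $H_{r}=f_{r}\circ g^{\ast }\bmod\fm^{M}$, using a subset of $S$ of the appropriate size. If $M=1$ they are just constant terms. We have
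\begin{equation*}
f\circ g\equiv \sum_{r}H_{r}(x_{1}^{p},\dots ,x_{n}^{p})\,g^{r}\pmod{\fm^{N}}.
\end{equation*}
For $z\in K^{n-1}$ let $J_{z}$ be generated by the $(w_{j}-z_{j})^{p}=w_{j}^{p}-z_{j}^{p}$. It follows that
\begin{equation}
\begin{gathered}
\widehat{H}\equiv \Phi _{z}(G_{1},\dots ,G_{n})\pmod{(t^{N})+J_{z}},\\
\Phi _{z}(y)=\sum_{r}H_{r}(t^{p},t^{p}z_{2}^{p},\dots ,t^{p}z_{n}^{p})\,y^{r}.
\end{gathered}
\label{local}
\end{equation}
The polynomial $\Phi _{z}$ has the form required by the Theorem at one point.

Choose $M$ values $z_{2}\in S$ with $\Delta (z_{2},w_{3},\dots ,w_{n})\neq 0$. For each of them choose $M$ values $z_{3}\in S$ that keep the polynomial nonzero, and so on. This is possible because $|S|\geq \deg \Delta +M$. The result is a tree whose $M^{n-1}$ leaves are good points.

We descend this tree one variable at a time, using (M). At the level of $w_{j}$ there are $M^{j-2}$ nodes. Each node evaluates $O(N^{n-j})$ univariate polynomials of degree $O(N)$ on $S$, in order to choose its children. For each $G_{i}$ it reduces $O(N^{n-j+1}p^{j-2})$ polynomials of degree $O(N)$ by the $M$ moduli $(w_{j}-z_{j})^{p}$. For each $H_{r}$ it evaluates $M^{n-j+1}$ polynomials of degree less than $M$ at the $M$ points $z_{j}^{p}$. So the tree, all the $G_{i}\bmod J_{z}$, and all the $\Phi _{z}$ are found in $\sO(N^{n})$ operations.

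At each leaf, Taylor shifts and the Theorem at one point compute (\ref{local}) in $\sO(Np^{n-1})$ operations. The total over the leaves is $\sO(N^{n})$. Now ascend the tree by Chinese remaindering, first in $w_{n}$ and last in $w_{2}$. At each node the moduli are pairwise coprime, and their product has degree $pM\geq N$. This recovers $\widehat{H}$, at the same cost as the descent.

Thus one problem of order $N$ reduces to $p^{n}$ problems of order $\lceil N/p\rceil $, at a cost of $\sO(N^{n})$. At depth $i$ there are $p^{ni}$ problems of order $N_{i}=\lceil N/p^{i}\rceil $. A depth $i\geq 1$ is reached only if $N_{i-1}\geq p$. This implies $N/p^{i-1}>p-1\geq p/2$, so $p^{i}<2N$ and $p^{i}N_{i}<3N$. Each of the $O(\log N)$ depths therefore costs $\sO(N^{n})$.

Finally we supply $S$. If $p=0$ or $p\geq (n^{2}+1)(N+1)$, take consecutive integers. Otherwise let $s=O(\log N)$ be least with $p^{s}\geq (n^{2}+1)(N+1)$, and take a monic irreducible $\mu \in \mathbb{F}_{p}[Z]$ of degree $s$. It can be found deterministically in time $\sqrt{p}\,(s\log p)^{O(1)}$ \cite{Shoup}. Run the algorithm in $K^{\prime }=K[Z]/(\mu )$, with $S\subset \mathbb{F}_{p}[Z]/(\mu )$.

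The ring $K^{\prime }$ is a product of fields, and we treat it by dynamic evaluation \cite{DDD}. Before each test or division, take the gcd of the element with the modulus. If a proper factor appears, restart with that factor as the modulus. There are fewer than $s$ restarts. Until a restart, every element tested is zero or a unit, so the computation projects to a valid run over each residue field of $K^{\prime }$. The elements of $S$ stay distinct in each of these fields. Hence every attempt obeys the cost bound, and the completed one gives $H$. An operation or a gcd in $K^{\prime }$ costs $s^{O(1)}$ operations in $K$. \ $\blacksquare $

\paragraph{Corollary I (unequal dimensions):}

For fixed $m$ and $n$, over any field, a series in $m$ variables can be composed with $m$ series in $n$ variables without constant term, modulo degree $N$, in $\sO(N^{m}+N^{n})$ operations. This is the size of the input and output, up to logarithms. It follows by adding unused variables or zero components until both dimensions equal $\max (m,n)$. \ $\blacksquare $

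\medskip
The constants $c_{n}$ above grow at least exponentially. In characteristic zero, choosing the good point at random makes the dependence on $n$ polynomial.

\paragraph{Corollary II (many variables):}

Let $K$ have characteristic zero, and let $D=\binom{N+n-1}{n}$ be the number of monomials of degree less than $N$. A Las Vegas algorithm computes $f\circ g\bmod\fm^{N}$ in an expected number $D\,(n\log N)^{O(1)}$ of operations, uniformly in $n$ and $N$.

\paragraph{Proof for many variables:}

Put $D_{k}=\binom{N+k-1}{k}$. Series in $k$ variables can be multiplied modulo degree $N$ in $D_{k}(\log D_{k})^{O(1)}$ operations \cite{LS}, and (M) accommodates the extra variable $t$. Also $ND_{k-1}\leq kD_{k}$ and $\log D\leq n\log N$. Since $L\leq (n+1)N$, all the rings of type B that we use, and their covers $R^{\prime }[x_{k}]/(x_{k}^{d})$, have rank $n^{O(1)}D$. So the first two Theorems hold in type B with the cost now claimed. Taylor shifts do not increase total degree, and they have this cost too when performed one variable at a time.

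Do not compute $\Delta $. Choose the coordinates of $z$ independently and uniformly from $\{1,\dots ,2n^{2}(N+1)\}$. By the Schwartz--Zippel lemma (see \cite{GG}), $z$ is good with probability at least $1/2$. Try to compute the frame as before. Start again if the remainder in (\ref{split}) vanishes to the working precision, if the required constant or linear term of $\omega $ is zero, or if the precision falls below $N$. None of these happens at a good point. Whenever the procedure finishes, (\ref{tri}) holds modulo $(t^{N})+J$ by construction, and nothing more is needed for correctness.

It remains to substitute without leaving the range of total degree less than $N$. Renumber the frame so that $j_{k}=k$. Then $G_{k}$ depends only on $\xi _{1},\dots ,\xi _{k}$. Let $\Gamma _{k}(\xi _{1})$ be its value at $\xi _{2}=\cdots =\xi _{n}=0$. Taylor shifts over $K[\xi _{1}]/(\xi _{1}^{N})$ give
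\begin{equation*}
f\bigl(c_{1}\xi _{1}^{e_{1}},\ \xi _{2}+\Gamma _{2},\ \dots ,\ \xi _{n}+\Gamma _{n}\bigr).
\end{equation*}
Apply the substitutions $\xi _{k}\mapsto G_{k}-\Gamma _{k}$ for $k=2,\dots ,n$, in this order. Each is an allowed change of one coordinate, and by triangularity the result is $f(G_{1},\dots ,G_{n})$. Convert back to $(t,w)$ and recover $H$ as in large characteristic. \ $\blacksquare $

\medskip
Two extensions remain open. The first is singular composition over rings that are not fields. Our algorithm tests for zero in order to find the exponents $e_{k}$, so it does not give a single arithmetic circuit valid for all $g$. A circuit without divisions does follow from the Theorem on invertible maps, at the price of one more variable. Over $K[\lambda ]/(\lambda ^{N})$ the map $x+\lambda g(x)$ is always invertible. If $f^{[k]}$ is the homogeneous part of $f$ of degree $k$, then $f\circ g$ is the coefficient of $\lambda ^{N-1}$ in $\sum_{k<N}\lambda ^{N-1-k}f^{[k]}(x+\lambda g)$. This costs $\sO(N^{n+1})$ operations over any commutative ring, and we do not know whether the extra factor $N$ can be removed. The second is to make Corollary II deterministic, or to prove it in small characteristic.

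In any fixed number of variables, then, composition over a field and reversion over a commutative ring cost no more than multiplication, up to a power of $\log N$.

\end{document}
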